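# Light vertex-fault-tolerant spanners in all graphs, and the size of edge-fault-tolerant spanners

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le, Solomon and Than constructed light vertex-fault-tolerant spanners for doubling metrics. We construct them for every weighted graph. We compare a spanner that tolerates $f$ vertex faults with the cheapest subgraph that preserves connectivity under $q$ vertex faults. For fixed stretch $(1+\varepsilon)(2k-1)$, the ratio is $\mathrm{poly}(f)\,n^{1/k}$ when $q=2f$, and can be linear in $n$ when $q=2f-1$. For $q=8f$ it is $O(f^{1-1/k}n^{1/k})$, which is optimal for small $\varepsilon$ under the girth conjecture.

We also show that, for every fixed even $k\ge4$, every graph has a $(2k-1)$-spanner that tolerates $f$ edge faults and has $O(f^{1/2-1/(2k)}n^{1+1/k}+fn)$ edges. This matches the known conditional lower bound in the remaining open cases, and disproves a conjecture of Bodwin, Dinitz and Robelle.

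## 1. Introduction

Input graphs are simple and undirected, with $n$ vertices and positive weights $w$. We assume $1\le f\le n$. Constants in $O(\cdot)$ are absolute unless a subscript is shown.

A subgraph $H\subseteq G$ is an *$f$-vertex-fault-tolerant ($f$-VFT) $t$-spanner* if $d_{H-F}\le t\cdot d_{G-F}$ for every set $F$ of at most $f$ vertices. Taking $F$ to be a set of edges defines *$f$-EFT* spanners.

The *girth conjecture* of Erdős asserts that there are $p$-vertex graphs with girth at least $2k+2$ and $\Omega_k(p^{1+1/k})$ edges. It is known for $k=1,2,3,5$. Conversely, the *Moore bound* says that a $p$-vertex graph of girth greater than $2k$ has $O(p^{1+1/k})$ edges.

### Weight under vertex faults

Le, Solomon and Than [LST23] proved that doubling metrics have $f$-VFT $(1+\varepsilon)$-spanners of weight $O(f^2)\,w(\mathrm{MST})$, for fixed $\varepsilon$ and dimension. This extended the Euclidean bound of Czumaj and Zhao [CZ04].

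In general graphs, the optimal number of edges for stretch $2k-1$ is $O(f^{1-1/k}n^{1+1/k})$ [BDPW18, BP19]. Without faults, stretch $(1+\varepsilon)(2k-1)$ is possible with weight $O(\varepsilon^{-1}n^{1/k})\,w(\mathrm{MST})$ [LS23, Bod25]. With faults the MST is no longer a usable benchmark, since a triangle must keep all its edges however heavy they are.

Bodwin, Dinitz, Koranteng and Wang [BDKW25] therefore compared spanners with connectivity preservers. Call $Q\subseteq G$ a *$q$-preserver* if $Q-F$ and $G-F$ have the same components for every set $F$ of at most $q$ vertices. Let $\mathrm{OPT}_q(G)$ be the least weight of a $q$-preserver.

For the edge-fault versions of these notions, [BDKW25] proved a ratio of $O_\varepsilon(f^{1/2}n^{1/k})$ at $q=2f$, and a lower bound linear in $n$ at $q=2f-1$. Their proof packs edge-disjoint Steiner forests, and they left vertex faults open. To our knowledge, no bound of order $n^{1/k}$ was known even for one vertex fault and an arbitrarily large constant $q$.

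**Theorem 1.** Let $k\ge2$, $0<\varepsilon\le1$ and $q\ge2f$. For every $q$-preserver $Q$ of $G$, there is an $f$-VFT $(1+\varepsilon)(2k-1)$-spanner $H\supseteq Q$ with
$$w(H)\le\left(1+O\!\left(\frac{k^5\Lambda}{\varepsilon^2}\cdot\frac{f^2}{q+1-2f}\cdot\Big(\frac nf\Big)^{1/k}\right)\right)w(Q).$$
Here $\Lambda=1$ if $q\ge 8f$, and $\Lambda=\log^3(2f)$ otherwise. Moreover, $H$ has $O(f^{1-1/k}n^{1+1/k})$ edges outside $Q$.

**Theorem 2.**

(a) For $t\ge1$ and $n\ge8ft$, there is an $n$-vertex graph in which every $f$-VFT $t$-spanner has weight at least $\frac{n}{4f^2t}\mathrm{OPT}_{2f-1}$.

(b) Assume the girth conjecture for $k$. For $t<2k+1$ and $q\ge f$, there are arbitrarily large graphs in which every $f$-VFT $t$-spanner has weight $\Omega_k\big(\frac{f^2}{q}(n/q)^{1/k}\big)\mathrm{OPT}_q$.

For fixed $k$ and fixed $\varepsilon\le1/k$, the worst-case ratio is therefore as follows.

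| Benchmark | Ratio |
|---|---|
| $\mathrm{OPT}_{2f-1}$ | $\Omega(n/f^2)$ |
| $\mathrm{OPT}_{2f}$ | $O(f^{2-1/k}\log^3(2f)\,n^{1/k})$ |
| $\mathrm{OPT}_{q}$ with $8f\le q=O(f)$ | $\Theta(f^{1-1/k}n^{1/k})$, with the lower bound under the girth conjecture |

### Size under edge faults

The size of $f$-EFT $(2k-1)$-spanners of general graphs has been studied since [CLPR10]. The case $k=2$ is settled. For $k\ge3$, the girth conjecture gives a lower bound of $\Omega_k(f^{1/2-1/(2k)}n^{1+1/k}+fn)$ [BDPW18, BDR22].

Bodwin, Dinitz and Robelle [BDR22] matched this bound for odd $k$. For even $k$ they proved $O(k^2f^{1/2}n^{1+1/k}+kfn)$. They conjectured that $\Omega(f^{1/2}n^{1+1/k})$ edges are necessary, and named this the main question left by their work.

**Theorem 3.** For even $k\ge4$, every graph has an $f$-EFT $(2k-1)$-spanner with
$$O\big(k^{3/2}f^{1/2-1/(2k)}n^{1+1/k}+k^2fn\big)$$
edges. At the cost of a further factor $O(k)$, it can be found in polynomial time.

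Taking $f=\lceil n^{1/k}\rceil$ disproves their conjecture unconditionally. Under the girth conjecture, the optimal size is now determined for every fixed $k$.

### Arbitrary metrics

In the model of [LST23], $G$ is the complete graph of a metric and the benchmark is the MST. Here a short argument gives a bound for every metric.

**Theorem 4.** For $k\ge1$ and $0<\varepsilon\le1$, every $n$-point metric has an $f$-VFT $(1+\varepsilon)(2k-1)$-spanner of weight $O(\varepsilon^{-1}f^2(n/f)^{1/k})\,w(\mathrm{MST})$.

In particular, stretch $O(\log n)$ is possible with weight $O(f^2)\,w(\mathrm{MST})$. This weight is necessary at any stretch, already for evenly spaced points on a line.

### Method

Theorem 1 uses the greedy algorithm started from $Q$, as in [BDKW25]. The new ingredient is a decomposition that replaces tree packing.

At each distance scale we repeatedly cut $Q$ between two vertices that $f$ faults can make far apart. Each cut creates one piece and about $2f$ boundary incidences, while every piece has at least $q+1$ boundary vertices. So there are few pieces when $q\ge2f$.

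Cutting all of $Q$ in this way would lose a power of $\log n$. We therefore cut off only small pieces, and show that the uncut part cannot contain the leaves of a large tree of greedy edges. This is enough for a Moore-type count.

We have not optimized the dependence on $k$ and $\varepsilon$. At $q=2f$, a gap of $O(f\log^3(2f))$ remains. The algorithm of Theorem 1 takes time $n^{O(f)}$ once $Q$ is given.

## 2. A fault-tolerant decomposition

Fix integers $f,g,r\ge1$ and $k\ge2$. Let $J$ be an unweighted bipartite graph, and let $T$ be a nonempty set of *terminals*, all on one side.

A *fault set* is a set of at most $f$ non-terminals. A fault set $F$ *separates* terminals $z,z'$ if $d_{J-F}(z,z')>2r$. Two terminals are *close* if no fault set separates them. We assume:

> **(P)** Every terminal $u$ has a *partner*: a terminal that is not close to $u$ and is joined to $u$ by $2f+g$ internally disjoint paths.

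A *separated $D$-tree on $U\subseteq T$* is an abstract complete $D$-ary tree of depth $k$, ordered from left to right, with the following properties.

- Its $D^k$ leaves are distinct terminals of $U$.
- Each tree edge $a$ carries a fault set $F_a$.
- For a leaf $z$ to the left of a leaf $z'$, let $a(z,z')$ be the first edge on the path from their lowest common ancestor to $z$. Then $F_{a(z,z')}$ separates $z$ and $z'$.

Put $\beta=10$ if $g\ge6f$, and $\beta=80f^2$ otherwise.

**Lemma 5.** Let $N\ge|E(J)|/(gr)$ and $s\ge2$. Then $T$ can be partitioned into $O(N\log^2s)$ clusters of pairwise close terminals and a remainder $U$, such that:

1. if $N\le s$, then $U$ is empty;
2. there is no separated $D$-tree on $U$ with $D\ge\beta$ and $D^k\ge\beta N/s$.

The proof occupies the rest of this section. Put
$$\sigma=sgr,\qquad \alpha=\frac{20\ln s}{r}.$$

### Pieces and balls

We maintain a partition of $E(J)$ into *pieces*, each viewed as a subgraph. We write $|P|$ for the number of edges of $P$. One piece, possibly empty, is the *reservoir*. Every other piece is *small*: it contains a terminal and has at most $\sigma$ edges. No terminal will lie in two pieces.

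The boundary $\partial P$ is the set of vertices of $P$ that also lie in another piece. A *split* replaces $P$ by $R$ and $P\setminus R$. Its *cost* is the number of vertices these two parts share. A split increases $\sum_P|\partial P|$ by at most twice its cost.

Let $z$ be a terminal of a piece $P$, and let $X$ be any set of non-terminals. The ball $B_j(z,X)$ consists of the edges of $P$ that have an endpoint at distance less than $j$ from $z$ in $P-X$. These endpoints are the *inner vertices* of the ball. Each vertex $h$ of the ball is reached from $z$ by a path of length at most $j$ whose vertices, except possibly $h$, are inner. This gives:

> **(B)** Suppose $F\subseteq X$ separates $z$ and $z'$. Then $z'$ is not in $B_r(z,X)$. If also $F\subseteq X'$, then every common vertex of $B_r(z,X)$ and $B_r(z',X')$ lies in $F$, so these balls share no edge.

This holds even if the two balls are taken at different times.

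The next claim is standard region growing [Awe85, LR99].

**Claim 6.** If $|B_r(z,X)|\le\sigma$, there is $j\le r$ such that $R=B_j(z,X)$ shares with $P\setminus R$ no terminal, and at most $g/16+\alpha|R|$ vertices outside $X$.

*Proof.* Write $B_j=B_j(z,X)$, and let $L_j$ be the set of vertices at distance exactly $j$ from $z$ in $P-X$. All shared vertices lie in $X\cup L_j$. For odd $j$, the set $L_j$ contains no terminal.

Suppose $|L_j|>g/16+\alpha|B_j|$ for every odd $j\le r$. Put $b_j=|B_j|+g/(16\alpha)$, with $B_{-1}=\emptyset$. Each vertex of $L_j$ has an edge to $L_{j-1}$, and these edges lie in $B_j\setminus B_{j-2}$. Hence $b_j-b_{j-2}>\alpha b_j$, so $b_j>e^\alpha b_{j-2}$. There are at least $r/2$ odd values of $j$, and therefore
$$s^{10}=e^{\alpha r/2}<1+16\alpha\sigma/g=1+320\,s\ln s.$$
This is false for $s\ge2$. ∎

### Stage 1: removing separated trees

If $N\le s$, make $E(J)$ a single small piece, leave the reservoir empty, and skip this stage. Otherwise the reservoir starts as $E(J)$.

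While the terminals of the reservoir carry a separated $D$-tree with $D\ge\beta$ and $\ell:=D^k\ge\beta N/s$, perform the following *round*.

If $g\ge6f$, call every tree edge *upper*, and let each leaf form its own *group*. Otherwise, call an edge upper if it is not incident to a leaf, and let the groups be the sets of sibling leaves. Write $F_z$ for the fault set on the edge above a leaf $z$. The edge $a(z,z')$ is upper when $z,z'$ lie in different groups, and is the edge above $z$ otherwise.

Initialize $X$ as the union of the fault sets on upper edges. Visit the leaves from left to right. At a leaf $z$, consider $B_r(z,X\cup F_z)$ in the current reservoir.

- If this ball has more than $\sigma$ edges, call $z$ *large* and add $F_z$ to $X$.
- Otherwise, split off the ball $R_z$ given by Claim 6 as a new small piece.

By (B), $R_z$ contains no later leaf. So each leaf is still in the reservoir when it is visited.

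If $z$ and a later leaf $z'$ are both large, then both balls were formed with $F_{a(z,z')}$ removed. By (B) they share no edge. The number of large leaves is thus at most
$$|E(J)|/\sigma\le N/s\le\ell/\beta.\tag{1}$$
In particular, every round removes terminals from the reservoir, so the stage ends. Let $U$ be the set of terminals in the final reservoir. Properties 1 and 2 hold.

It remains to bound the cost of these splits. Say that $z$ *meets* $h$ if $h$ is a vertex of $R_z$ and belonged to $X\cup F_z$ when $R_z$ was split off.

**Claim 7.** In each round, the number of meetings is at most $f+g/4$ times the number of splits.

*Proof.* Let $u$ be the number of upper edges, and let $\mu(h)$ be the number of upper edges $a$ with $h\in F_a$.

Suppose $h$ is met from $j$ groups. Choose one meeting leaf from each, say $z_1,\dots,z_j$ from left to right. By (B), $h\in F_{a(z_i,z_{i+1})}$ for each $i<j$. These $j-1$ upper edges are distinct, because $z_i$ is the last chosen leaf below the $i$-th of them. Hence $j\le1+\mu(h)$.

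Let $X$ now denote its value at the end of the round. The number of pairs consisting of a vertex $h\in X$ and a group that meets it is at most
$$\sum_{h\in X}(1+\mu(h))\le|X|+fu.\tag{2}$$

*Case $g\ge6f$.* Groups are single leaves and every $F_z$ is contained in $X$. Also $|X|\le fu$ and $u\le10\ell/9$. By (2) there are at most $20f\ell/9$ meetings, and by (1) there are at least $9\ell/10$ splits. The ratio is less than $2.5f\le f+g/4$.

*Case $g<6f$.* Each split leaf $z$ meets at most $f$ vertices of $F_z$. Call its other meetings *extra*.

Fix a group and a vertex $h$. Let $z$ be the first leaf of the group with an extra meeting at $h$. There is a path of length at most $r$ from $z$ to $h$ that avoids $F_z$.

Let $z'$ be a later leaf of the group that meets $h$. Since $F_z$ separates $z$ and $z'$, the path of length at most $r$ from $z'$ to $h$ in $R_{z'}$ contains a vertex of $F_z$. This vertex is not $h$, so it is an inner vertex of $R_{z'}$. An inner vertex loses all its reservoir edges in the split, so different leaves $z'$ use different vertices of $F_z$. Hence the group has at most $f+1$ extra meetings at $h$.

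Here $u\le2\ell/D\le2\ell/\beta$, and (1) gives $|X|\le fu+f\ell/\beta$. By (2), the number of extra meetings is at most
$$(f+1)\cdot5f\ell/\beta\le\ell/8.$$
There are at least $\ell/2$ splits, so this is at most $1/4\le g/4$ per split. ∎

The split at $z$ costs at most $g/16+\alpha|R_z|$ plus the number of vertices that $z$ meets.

### Stage 2: splitting small pieces

Suppose a small piece $P$ contains terminals $z,z'$ separated by a fault set $F$. By (B), the balls $B_r(z,F)$ and $B_r(z',F)$ in $P$ share no edge, and neither contains the other's center. Apply Claim 6 to the smaller ball. It gives a split with $|R|\le|P|/2$ and cost at most $f+g/16+\alpha|R|$. Both parts contain terminals.

Repeat until the terminals of each small piece are pairwise close. These sets of terminals are the clusters.

### Counting the clusters

Let $p$ be the final number of small pieces. Each split creates one more small piece, so there were at most $p$ splits.

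Consider the term $\alpha|R|$ in the cost of a split. If it is at most $g/16$, charge it to the split. Otherwise charge $\alpha$ to each edge of $R$.

An edge is charged at most once in Stage 1. Each time it is charged in Stage 2, its piece shrinks by a factor of at least two, to a size between $g/(16\alpha)$ and $\sigma$. Since $16\alpha\sigma/g=320\,s\ln s$, each edge is charged $O(\log s)$ times. With Claim 7, the total cost of all splits is at most
$$\Big(f+\frac g4+\frac g{16}+\frac g{16}\Big)p+O(\alpha\log s)\,|E(J)|\le\Big(f+\frac{3g}8\Big)p+O(gN\log^2s).$$

Each final small piece $P$ contains some terminal, and does not contain that terminal's partner. Each of the $2f+g$ paths between them starts with an edge in $P$ and ends with an edge outside $P$. So each has an internal vertex in $\partial P$, and $|\partial P|\ge2f+g$. Therefore
$$(2f+g)\,p\le\sum_P|\partial P|\le\Big(2f+\frac{3g}4\Big)p+O(gN\log^2s).$$
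This gives $p=O(N\log^2s)$ and proves Lemma 5. ∎

## 3. Proof of Theorem 1

Put $t=(1+\varepsilon)(2k-1)$ and $g=q+1-2f$.

### The algorithm

Start with $H=Q$ and scan the other edges of $G$ in nondecreasing order of weight. Add $e=uv$ if there is a set $F_e\subseteq V\setminus\{u,v\}$ with $|F_e|\le f$ such that, in the current graph,
$$d_{H-F_e}(u,v)>t\,w(e).$$
Under any $f$ faults, every surviving edge of $G$ has stretch at most $t$. So the output is an $f$-VFT $t$-spanner. The words *earlier* and *later* refer to the scanning order.

If $uv$ is an edge of $G$ outside $Q$, then no $q$ other vertices disconnect $u$ from $v$ in $Q$. By Menger's theorem, $Q$ contains $q+1=2f+g$ internally disjoint $u$–$v$ paths.

### Sampling

As in [DK11, BP19], put each vertex in a set $S$ independently with probability $1/(2f)$. Let $E_S$ consist of the added edges $e$ that have both ends in $S$ and satisfy $F_e\cap S=\emptyset$. Each added edge lies in $E_S$ with probability at least $1/(8f^2)$. Put $M=|S|$.

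The graph $(S,E_S)$ has girth greater than $2k$, since the latest edge of a shorter cycle would not have been added. So $|E_S|=O(M^{1+1/k})$. As $\mathbb E M^2=O((n/f)^2)$, taking expectations gives the bound on the number of added edges.

For the weight we prove that, for every $S$,
$$w(E_S)=O\big(k^5\varepsilon^{-2}\log^3\beta\big)\,M^{1/k}\,\frac{w(Q)}g.\tag{3}$$
Since $\mathbb E M^{1/k}\le(n/2f)^{1/k}$ and $\log^3\beta=O(\Lambda)$, the theorem follows.

### One weight class

Fix $S$. Following [CDNS92], we bound each weight class through a graph of clusters. For an integer power $W$ of $1+\varepsilon/2$, let $E_W$ be the set of edges of $E_S$ with weight in $[W,(1+\varepsilon/2)W)$. Assume it is nonempty, and put
$$N=\frac{32\,w(Q)}{\varepsilon gW}.$$

**Lemma 8.** For every $s\ge2$,
$$|E_W|=O\big((N\log^2s)^{1+1/k}+k\beta M(N/s)^{1/k}\big).$$

*Proof.* Scaling all weights does not change $N$, so assume that all weights are at least $2$ and that $\varepsilon W\ge8$. Let $r=\lfloor\varepsilon W/8\rfloor\ge\varepsilon W/16$.

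Form $J$ by replacing each edge $e$ of $Q$ with a path of $2\lceil w(e)/2\rceil$ unit edges. Then $J$ is bipartite with $V$ on one side, and $|E(J)|\le2w(Q)\le Ngr$. Let $T$ be the set of endpoints of $E_W$. For $e\in E_W$, the set $F_e$ avoids $T$ and so is a fault set. We use the following fact.

> **(∗)** The ends of $e\in E_W$ are not joined by a walk made of at most $2k-1$ earlier edges of $E_W$ and at most $2k$ paths in $J-F_e$, each of length at most $2r$.

Indeed, such a walk gives a walk in $H-F_e$, at the time $e$ was scanned, of weight at most
$$(2k-1)(1+\varepsilon/2)W+k\varepsilon W/2\le tW\le t\,w(e).$$

By (∗), the two ends of an edge of $E_W$ are not close. Hence (P) holds, and Lemma 5 applies.

Let $\Gamma$ be the multigraph with edge set $E_W$ whose nodes are the clusters and the individual terminals of $U$. It has at most $M$ nodes.

The multigraph $\Gamma$ has no cycle of length at most $2k$, including loops and parallel pairs. Otherwise, take the latest edge $e$ of such a cycle. Each cluster on the cycle can be crossed by a path of length at most $2r$ in $J-F_e$, contradicting (∗).

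By the Moore bound, $O((N\log^2s)^{1+1/k})$ edges join two clusters. If $N\le s$, there are no other edges and we are done. Otherwise put
$$D=\lceil\beta(N/s)^{1/k}\rceil\le2\beta(N/s)^{1/k}.$$
Then $D\ge\beta$ and $D^k\ge\beta N/s$. Let $\Gamma'$ consist either of the edges with both ends in $U$, or of the edges with exactly one end in $U$. It suffices to show that, in each case, $\Gamma'$ has at most $kDM$ edges.

Suppose it has more. In each of $k$ rounds, let every node mark its $D$ earliest remaining edges of $\Gamma'$, or all of them if it has fewer. Then delete the marked edges. An edge that survives round $i$ has, at each end, $D$ earlier edges marked in round $i$. Those edges survived round $i-1$.

Some edge survives all $k$ rounds. From either of its ends we can therefore grow a complete $D$-ary tree of depth $k$, using edges marked in rounds $k,k-1,\dots,1$. The edges get strictly earlier along every downward path. The nodes of the tree are distinct because the girth exceeds $2k$. We choose the starting end so that the leaves lie in $U$. This is automatic for the first choice of $\Gamma'$, and possible by parity for the second.

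Order the children of each node from the latest edge to the earliest. For a leaf $z$ to the left of a leaf $z'$, the edge $e=a(z,z')$ is then the latest on the tree path from $z$ to $z'$. This path has at most $2k$ edges and at most $2k-1$ internal nodes. A path of length at most $2r$ from $z$ to $z'$ in $J-F_e$ would therefore contradict (∗). So $F_e$ separates $z$ and $z'$.

We have found a separated $D$-tree on $U$, contradicting Lemma 5. ∎

### Summing the classes

Put $y=M/N$ and $\Phi=M^{1/k}w(Q)/(\varepsilon g)$. Then $W=32\,y\,\Phi/M^{1+1/k}$. As $W$ varies, $y$ runs through a geometric progression with $O(1/\varepsilon)$ terms per doubling.

If $y\le1$, the bound $|E_W|=O(M^{1+1/k})$ gives $w(E_W)=O(y\Phi)$. These classes contribute $O(\Phi/\varepsilon)$ in total.

If $y>1$, apply Lemma 8 with $s=(\beta y^2)^k$. It gives
$$w(E_W)=O(\Phi)\Big(y^{-1/k}\big(k\log(\beta y)\big)^{2+2/k}+k/y\Big).$$
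The first term dominates. Since $k^{2/k}=O(1)$ and $2+2/k\le3$, these classes contribute at most
$$O\Big(\frac\Phi\varepsilon\,k^2\log^3\beta\Big)\sum_{i\ge1}2^{-i/k}\,i^{2+2/k}=O\Big(\frac\Phi\varepsilon\,k^5\log^3\beta\Big).$$
This proves (3), and with it Theorem 1. ∎

## 4. Proof of Theorem 2

**(a)** This is a vertex-fault counterpart of the lower bound in [BDKW25]. On $\mathbb Z_n$, join all pairs at cyclic distance at most $f$ by edges of weight $1$. This graph, the $f$-th power of the cycle, is $2f$-connected. Add the $n$ edges $\{i,i+f+1\}$, each of weight $W=n/(4ft)\ge2$. Then $\mathrm{OPT}_{2f-1}\le fn$.

Let the vertices $i+1,\dots,i+f$ fail. The only surviving edge across this gap is $\{i,i+f+1\}$. Any other path between its ends goes around the cycle, so its weight is at least
$$\frac{n-f-1}{f+1}\ge\frac n{2f}-1>tW.$$
Thus every $f$-VFT $t$-spanner contains all $n$ heavy edges, and the ratio is at least $nW/(fn)=n/(4f^2t)$.

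**(b)** Take a connected $p$-vertex graph $\Gamma$ with girth at least $2k+2$ and $\Omega_k(p^{1+1/k})$ edges, and fix a spanning tree. Replace each node by a clique on $q+1$ vertices, and designate $a=\lfloor f/2\rfloor+1$ of them as *ports*. Give all the clique edges together total weight $1$.

Replace each tree edge by a perfect matching between the two cliques. Replace each other edge by a complete bipartite graph between the two sets of ports. All these edges have weight $1$. The cliques and matchings stay connected after any $q$ vertex faults, so $\mathrm{OPT}_q\le(q+1)p=n$.

Take an edge $uv$ of one of the complete bipartite graphs, and let the other $2a-2\le f$ ports of its two cliques fail. Any other $u$–$v$ path projects to a walk in $\Gamma$ that avoids the corresponding edge. Its weight is therefore at least $2k+1>t$.

So all $a^2(|E(\Gamma)|-p+1)$ such edges are needed. For large $p$, the ratio is $\Omega_k(f^2p^{1/k}/q)$. ∎

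## 5. Proof of Theorem 3

Start with $H$ empty and scan the edges in nondecreasing order of weight. Add $e$ if some set $F_e$ of at most $f$ edges of the current $H$ meets every path in $H$ of at most $2k-1$ edges between the ends of $e$. The output is an $f$-EFT $(2k-1)$-spanner.

For polynomial time, use the test of [DR20]. Greedily look for $f+1$ edge-disjoint such paths, and add $e$ if this fails. The edges of the paths found serve as $F_e$. The analysis below then applies with $(2k-1)f$ in place of $f$.

### Clean trails

Delete the edges of $H$ that lie in more than $2f$ of the sets $F_e$. At least half the edges remain. We work with these from now on, and let $m$ be their number.

Two edges $e,e'$ *conflict* if $e\in F_{e'}$ or $e'\in F_e$. Each edge conflicts with at most $3f$ others. A trail, meaning a walk with distinct edges, is *clean* if no two of its edges conflict. Its *top edge* is its latest edge. Put $\Delta=4kf$.

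The next observation, and its recursive use, come from [BDR22].

**Lemma 9.** For any vertices $x,y$, the clean $x$–$y$ trails with between $1$ and $k$ edges have at most $\Delta$ distinct top edges.

*Proof.* Let $P$ be such a trail with the earliest top edge, and let $P'$ be one with a later top edge $e$. Then $P\cup(P'-e)$ contains a path of at most $2k-1$ earlier edges between the ends of $e$. So $F_e$ meets this path. Since $P'$ is clean, $F_e$ meets $P$. Thus $e$ is one of the at most $3kf$ edges that conflict with an edge of $P$. ∎

Let $G_{xy}=G_{yx}$ be the graph formed by these top edges. Orient each of its edges away from an endpoint of smaller degree in $G_{xy}$, breaking ties arbitrarily. A vertex of out-degree $j$ has $j$ neighbors of degree at least $j$, so $j^2\le2\Delta$. Hence
$$\text{every out-degree in }G_{xy}\text{ is at most }\sqrt{2\Delta}.\tag{4}$$

The new step is to count trails of length $k$ together with one extra side edge. By (4), the side edge lets us specify one vertex of the trail in $\sqrt{2\Delta}$ ways instead of $\Delta$.

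### Constructing many configurations

Let $D=\lfloor m/(4kn)\rfloor$. If $D<2\Delta$, then $m=O(k^2fn)$ and we are done. So assume $D\ge2\Delta$.

In each of $k$ rounds, let every vertex mark its $D$ earliest and its $D$ latest remaining edges, or all of them if it has fewer than $2D$. Then delete the marked edges. At least $m/2\ge Dn$ edges survive all rounds.

An edge that survives round $i$ has, at each end, $D$ earlier and $D$ later edges marked in round $i$. Let $L(v)$ be the set of at most $D$ earliest edges marked by $v$ in round $k$.

Build a *configuration* as follows, keeping all chosen edges distinct and non-conflicting.

1. Choose an edge that survives all rounds. At each end $v$, choose an edge of $L(v)$. This gives a clean trail $a,b,c,d$ with top edge $bc$. Reverse the names if necessary, so that this edge is oriented from $c$ to $b$ in $G_{ad}$.
2. Put $e_1=ab$ and $e_2=bc$. Starting from $c$, extend $e_1,e_2$ to a trail $e_1,\dots,e_k$ whose edges satisfy, in scanning order,
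$$e_1<e_2<e_3>e_4<e_5>\dots<e_{k-1}>e_k.$$
For $j\ge3$, take $e_j$ among the edges marked in round $k+3-j$.

The configuration consists of the trail $e_1,\dots,e_k$ and the side edge $cd$.

After the first edge we make $k$ choices. Each has at least $D$ candidates, of which at most $k(3f+1)\le D/2$ repeat or conflict with a chosen edge. Different choices give different configurations. So there are at least
$$Dn\,(D/2)^k\tag{5}$$
configurations.

### Bounding the number of configurations

Call $e_3,e_5,\dots,e_{k-1}$ the *peaks*. There are $(k-2)/2\ge1$ of them. A *segment* is a subtrail that begins at the start of the trail or just after a peak, and finishes at the end of the trail or just before a peak. If a segment contains a peak, then its top edge is a peak.

Fix the position and the two end vertices of a segment with $j$ peaks. Let $A_j$ be the maximum number of possibilities for its sequence of directed peaks. To specify this sequence, choose which peak is the top edge. Then choose that edge and its direction, in at most $2\Delta$ ways by Lemma 9. Two segments with known ends remain. Hence $A_0=1$ and
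$$A_j\le2\Delta\sum_{i=1}^jA_{i-1}A_{j-i}.$$
The $j$-th Catalan number is at most $4^j$, so $A_j\le(8\Delta)^j$.

A configuration is determined by the following data.

- The two ends of the trail, including $a$. There are at most $n^2$ choices.
- The directed peaks. There are at most $(8\Delta)^{(k-2)/2}$ choices. Now every vertex of the trail except $b$ is known, including $c$.
- The side edge $cd\in L(c)$. There are at most $D$ choices.
- The vertex $b$, which is an out-neighbor of $c$ in $G_{ad}$. By (4), there are at most $\sqrt{2\Delta}$ choices.

Comparing with (5) gives
$$(D/2)^k\le n\,(8\Delta)^{(k-1)/2}.$$
Thus $D=O\big((kf)^{1/2-1/(2k)}n^{1/k}\big)$. The theorem follows from $|E(H)|\le2m\le8kn(D+1)$. ∎

## 6. Proof of Theorem 4

Write $\tau=w(\mathrm{MST})$. If $n<2f$, the complete graph has weight $O(f^2)\tau$, so assume $n\ge2f$.

Order the points along a Hamiltonian path of weight at most $2\tau$. Cut this order into blocks of between $2f$ and $4f$ points. Let $Q$ join all pairs in the same block or in consecutive blocks. Each edge of the path lies between $O(f^2)$ such pairs, so $w(Q)=O(f^2)\tau$ by the triangle inequality.

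Run the greedy algorithm of Section 3 from $Q$, with $t=(1+\varepsilon)(2k-1)$. Let $S$ contain one uniformly random point from each block, and define $E_S$ as before. Each added edge joins two different blocks, so it lies in $E_S$ with probability at least $(4f)^{-2}/2$.

The path $\Pi$ that visits $S$ in order lies in $Q$ and has weight at most $2\tau$. Let $Y$ be the ordinary greedy $t$-spanner of $\Pi\cup E_S$, with the edges of $E_S$ scanned in their original order.

Every $e\in E_S$ belongs to $Y$. Indeed, $\Pi$ and the earlier edges of $E_S$ were all present in $H-F_e$ when $e$ was added to $H$.

A greedy $t$-spanner contains a minimum spanning tree of its input, and has no $t$-spanner other than itself [FS20]. Applying the fault-free bound of [LS23, Bod25], stated in Section 1, to the graph $Y$ therefore gives
$$w(E_S)\le w(Y)=O\big(\varepsilon^{-1}|S|^{1/k}\big)\,w(\Pi)=O\big(\varepsilon^{-1}(n/f)^{1/k}\big)\,\tau.$$
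Taking expectations proves the theorem. ∎
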